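\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,hyperref}
\usepackage[margin=2.8cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\Si}{\Sigma}
\newcommand{\Ga}{\Gamma}
\newcommand{\De}{\Delta}
\newcommand{\na}{\nabla}
\newcommand{\pa}{\partial}
\newcommand{\de}{\delta}
\newcommand{\ve}{\varepsilon}
\newcommand{\al}{\alpha}
\newcommand{\la}{\lambda}
\newcommand{\vp}{\varphi}
\newcommand{\ol}{\overline}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\les}{\lesssim}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Sharp stability for Serrin's problem in convex cones]{Sharp stability for a Serrin-type problem in convex cones without uniform regularity}
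\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Lipschitz stability for Serrin's problem in a convex cone, in an $L^2$-pseudodistance, with a constant that depends only on the cone and on a bound for the isoperimetric ratio of the domain. The admissible range for this bound is optimal. When several bubbles can form, we prove closeness to a union of sectors at a linear rate. We also obtain the optimal rate in the Hausdorff distance for every $L^p$ deviation of the normal derivative, $1\le p\le\infty$; it is linear for $p>N-1$. The results include the classical problem in $\RR^N$.
\end{abstract}

\keywords{Serrin's overdetermined problem, convex cones, stability, bubbling, integral identities}
\subjclass{Primary 35N25, 35B35; Secondary 35A23}
\maketitle

\section{Introduction}

This paper concerns the stability of spherical sectors for a Serrin-type problem in convex cones. The aim is to obtain optimal rates with constants that do not depend on the regularity of the domain.

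Let $\Si\subseteq\RR^N$, $N\ge2$, be a nonempty open convex cone with vertex at the origin. No smoothness is required, and $\Si=\RR^N$ is allowed. For a nonempty bounded open set $D\subset\Si$, put $\Ga_0=\Si\cap\pa D$ and $\Ga_1=\pa D\setminus\ol\Ga_0$, and consider
\begin{equation}\label{pb}
\De u=N\ \text{ in } D,\qquad u=0\ \text{ on }\Ga_0,\qquad u_\nu=0\ \text{ on }\Ga_1 ,
\end{equation}
where $\nu$ is the outer unit normal. The solution and the test functions lie in $\{\vp\in H^1(\Si):\vp=0\text{ a.e.\ outside }D\}$. We call $D$ \emph{admissible} if:
\begin{itemize}
\item $\Ga_0$ is a $C^2$ hypersurface of finite area, with $D$ locally on one side of it;
\item $\cH^{N-1}(\ol\Ga_0\cap\pa\Si)=0$;
\item $u$ is Lipschitz continuous.
\end{itemize}
These assumptions are purely qualitative. They hold in the setting of \cite{PPR}, and for every bounded $C^2$ open set if $\Si=\RR^N$.

The mean of $u_\nu$ on $\Ga_0$ is $R=N|D|/|\Ga_0|$. If $u_\nu\equiv R$ and $D$ is connected, then $D=\Si\cap B_R(z)$. This is due to Serrin \cite{Se} and Weinberger \cite{We} in $\RR^N$, and to Pacella and Tralli \cite{PT} and Poggesi \cite{Po} in cones. Pacella, Poggesi and Roncoroni \cite[Theorem 1.1]{PPR} proved the stability estimate
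\begin{equation}\label{ppr}
\||x-z|-R\|_{L^2(\Ga_0)}\le C\,\|u_\nu^2-R^2\|_{L^2(\Ga_0)},
\end{equation}
where $C$ depends on a positive lower bound for $u_\nu$ and on weighted Poincar\'e constants of $D$. In $\RR^N$, Lipschitz estimates in integral distances go back to Feldman \cite{Fe}; see also \cite{MP2,MP3}. There too the constants depend on the regularity of $D$, as they do in the recent extension \cite{CGPS} to anisotropic $p$-Laplacians. We show that all this information can be replaced by a bound on the isoperimetric ratio $|D|/R^N=|\Ga_0|^N/(N^N|D|^{N-1})$.

Let $L=\ol\Si\cap(-\ol\Si)$ be the largest linear subspace of $\ol\Si$, and set
\[
V=|\Si\cap B_1|,\qquad
\Theta_*=\inf_{e\in\ol\Si\setminus L}|(\Si+\RR e)\cap B_1|,\qquad
\Theta_1=\begin{cases}\Theta_*&\text{if }L=\{0\},\\ \min\{\Theta_*,2V\}&\text{otherwise.}\end{cases}
\]
The isoperimetric ratio is always at least $V$. We have $\Theta_1>V$. Indeed, the infimum may be taken over the compact set $\ol\Si\cap L^\perp\cap\mathbb S^{N-1}$, on which the volume is lower semicontinuous and larger than $V$. For $\Si=\RR^N$ we have $\Theta_*=\infty$ and $\Theta_1=2|B_1|$. For a circular cone, $\Theta_1=|B_1|/2$.

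By a dilation, \emph{we assume from now on that $R=1$}, and we write
\[
\de=\|u_\nu-1\|_{L^2(\Ga_0)},\qquad \ve=\|u_\nu^2-1\|_{L^1(\Ga_0)} .
\]
Thus $\de^2\le\ve\le 2|\Ga_0|^{1/2}\de+\de^2$.

\begin{thm}[Lipschitz stability in an $L^2$-pseudodistance]\label{T1}
Let $\Theta<\Theta_1$. For every admissible $D$ with $|D|\le\Theta$ there is $z\in L$ such that
\[
\int_{\Ga_0}\min\{1,|x-z-\nu|^2\}\,dS\le C\int_{\Ga_0}(u_\nu-1)^2\,dS ,
\]
where $C$ depends only on $\Si$ and $\Theta$.
\end{thm}

Since $||x-z|-1|\le|x-z-\nu|$, this controls the left-hand side of \eqref{ppr}, as well as the normal. The truncation is needed, because a tiny ball can be added to $D$ at any distance. It can be removed at the cost of a factor $(1+\rho_e)^2$, where
\[
\rho_e=\max_{\ol\Ga_0}|x-z|,\qquad \rho_i=\min_{\ol\Ga_0}|x-z| .
\]
The theorem is false for every $\Theta>\Theta_1$, in every convex cone (Section \ref{S6}). If $2V<\Theta_*$, the first obstruction is bubbling, which the next theorem describes. In $\RR^N$ it applies to every $\Theta$.

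\begin{thm}[Linear stability with several bubbles]\label{T2}
Let $\Theta<\Theta_*$. For every admissible $D$ with $|D|\le\Theta$ there are $m\ge1$ and $z_1,\dots,z_m\in L$ such that
\[
\big||D|-mV\big|+\Big|D\,\triangle\bigcup_{i=1}^m\big(\Si\cap B_1(z_i)\big)\Big|+\int_{\Ga_0}\min_i\min\{1,|x-z_i-\nu|^2\}\,dS\le C\ve ,
\]
where $C$ depends only on $\Si$ and $\Theta$.
\end{thm}

For $\Si=\RR^N$, closeness to a union of balls was proved by Brandolini, Nitsch, Salani and Trombetti \cite{BNST}, with a H\"older rate and under a uniform bound on $|\na u|$.

We turn to the Hausdorff distance. Let $f^*$ be the decreasing rearrangement of $f=|u_\nu-1|$ on $\Ga_0$, and let $f^{**}(s)=\frac1s\int_0^sf^*$.

\begin{thm}[Stability in terms of $\rho_e-\rho_i$]\label{T3}
Let $\Theta<\Theta_1$ and $\la\ge1$. Let $D$ be admissible and connected, with $|D|\le\Theta$ and $\la^{-1}\le u_\nu\le\la$ on $\Ga_0$. Then, for some $z\in L$,
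\[
\rho_e-\rho_i\le C\,\cN,\qquad \cN:=\int_0^1f^{**}(\ell^{N-1})\,d\ell ,
\]
where $C$ depends only on $\Si$, $\Theta$ and $\la$.
\end{thm}

For $N\ge3$, $\cN$ is equivalent to the Lorentz norm of $f$ in $L^{N-1,1}(\Ga_0)$.

\begin{cor}\label{C}
Under the assumptions of Theorem \ref{T3}, let $1\le p\le\infty$ and $\de_p=\|u_\nu-1\|_{L^p(\Ga_0)}$. Then
\[
\rho_e-\rho_i\le C(\Si,\Theta,\la,p)\begin{cases}
\de_p&\text{if }p>N-1,\\
\de_p\,[\log(2+1/\de_p)]^{1-1/p}&\text{if }p=N-1\ge2,\\
\de_p\,\log(2+1/\de_p)&\text{if }p=N-1=1,\\
\de_p^{\,p/(N-1)}&\text{if }p<N-1.
\end{cases}
\]
In particular, every connected admissible $D$ with $|D|\le\Theta$ and $\de_\infty\le1/2$ satisfies $\rho_e-\rho_i\le C(\Si,\Theta)\,\de_\infty$.
\end{cor}

In this class all four rates are optimal, already for $\Si=\RR^N$. For $p=2$ they are $\de$, $\de\sqrt{\log(1/\de)}$ and $\de^{2/(N-1)}$, for $N=2$, $N=3$ and $N\ge4$ respectively. Theorem 1.2 of \cite{PPR} gives $\de\log(1/\de)$ for $N=2$ and $\de^{2/N}$ for $N\ge3$, under the same bounds on $u_\nu$ and a uniform cone condition. The exponent $2/(N-1)$ was known under uniform sphere conditions \cite{MP3,PPR}; for uniformly $C^{2,\gamma}$ domains in $\RR^N$, \cite{MP6} gives $4/(N+1)$. The linear bounds for $\rho_e-\rho_i$ in all dimensions that we know of use a Lipschitz or H\"older norm of the deviation \cite{CMV,GO}. For an operator of Monge--Amp\`ere type, \cite{HJZ} obtains a linear bound in $L^p$, $p>N$, for uniformly $C^{3,\al}$ domains.

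Unlike those of \cite{PPR}, our constants are not explicit, since one step uses compactness. We also prove nothing for $|D|\ge\Theta_*$, where \eqref{ppr} still applies with its domain-dependent constant.

The proofs start from Weinberger's $P$-function, the integral identity of \cite{MP2,Fe,Po}, and the trace identity of \cite{Fe}. We truncate these identities so that no bound on $u_\nu$ or on the diameter is needed. We then replace the Poincar\'e inequality on $D$ by a Hardy-type identity, \eqref{hardy} below. It transfers the estimate to the region where $-u$ is large, and this region is a union of small sectors up to a set of measure $O(\de^2)$.

\subsection*{Organization of the paper}
Section \ref{S2} contains the integral identities and Section \ref{S3} locates the bubbles roughly. Theorems \ref{T1} and \ref{T2} are proved in Section \ref{S4}, and Theorem \ref{T3} in Section \ref{S5}. Section \ref{S6} discusses optimality.

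\section{Preliminary estimates}\label{S2}

Throughout, $D$ is admissible and $|D|\le\Theta<\Theta_*$. The constants in $\les$ and $O(\cdot)$ depend only on $\Si$ and $\Theta$. We write $\Ga=\Ga_0$, $g=u_\nu$, and $v=-u$, extended by zero to $\Si$. Then $v>0$ in $D$ and $\na v=-g\nu$ on $\Ga$. Set
\[
P=\tfrac12|\na v|^2+v,\qquad Q=\sqrt{2P},\qquad \xi=x+\na v,\qquad H=\na\xi,\qquad U=\{x\in\ol\Si:v(x)>0\}.
\]
In $D$ the matrix $H$ is symmetric and trace free, $\na P=H\na v$, and $\De P=|H|^2$. On the sector $\Si\cap B_1(z)$ one has $Q\equiv1$ and $\xi\equiv z$. For $z\in L$ let
\[
h_z=v+\tfrac12(|x-z|^2-1),\qquad k_z=(x-z)\cdot\na h_z-h_z .
\]
With $r=|x-z|$, a direct computation gives, a.e.\ in $\Si$,
\begin{equation}\label{k}
\na h_z=\xi-z,\qquad 2k_z=|\xi-z|^2+1-Q^2,\qquad \pa_r(h_z/r)=k_z/r^2 .
\end{equation}
We use the isoperimetric inequality in convex cones \cite{LP},
\begin{equation}\label{iso}
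\operatorname{Per}(E;\Si)\ge NV^{1/N}|E|^{\frac{N-1}N},
\end{equation}
and the equivalent Sobolev inequality. Since $|\Ga|=N|D|$, it gives $|D|\ge V$. By Talenti's level set argument \cite{Ta}, it also gives $v\le\frac12(|D|/V)^{2/N}\les1$.

Fix a smooth nondecreasing $\theta$ with $\theta=0$ near $(-\infty,0]$ and $\theta=1$ on $[1,\infty)$. Put $\theta_s=\theta(v/s)$ and $d\mu_s=\na\theta_s\cdot\na v\,dx$. For $\psi\in C^{1,1}$ let $\psi_s(t)=\int_0^t\theta(\tau/s)\psi'(\tau)\,d\tau$. When $\psi(t)=t$ we write $v_s$ for $\psi_s(v)$.

\begin{lem}\label{Lgreen}
For Lipschitz $\vp$,
\begin{equation}\label{green}
\int_\Ga\vp g=\int_D(N\vp-\na v\cdot\na\vp).
\end{equation}
If $F$ is bounded and continuous on $D\cup\Ga$, then $\int F\,d\mu_s\to\int_\Ga Fg$ as $s\to0$. If also $F\in H^1_{loc}(U)$, then
\begin{equation}\label{lim}
-\int_D\na\psi_s(v)\cdot\na F\longrightarrow\psi'(0)\int_\Ga Fg+\int_DF\big(\psi''(v)|\na v|^2-N\psi'(v)\big).
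\end{equation}
\end{lem}

\begin{proof}
Testing the equation with $\vp\theta_s$ shows that $\mu_s$ converges weakly to a measure $\mu$ on $\ol\Si$, and that $\int\vp\,d\mu$ is the right-hand side of \eqref{green}. This measure equals $g\,dS$ in $\Si$ and vanishes outside $\ol\Ga$. Since $v$ is Lipschitz, $\mu(B_r(x))\le C_ur^{N-1}$ for $r\le1$, so $\mu(\ol\Ga\cap\pa\Si)=0$. This proves the first two claims. For \eqref{lim}, test with $\theta_s\psi'(v)F$.
\end{proof}

Convexity is used through the following fact. Let $K$ be a bounded convex domain, and let $Z\in H^1(K)$ solve a homogeneous Neumann problem with $\De Z\in L^2(K)$. Then $Z\in H^2(K)$ \cite[Theorem 3.2.1.3]{Gr}, and for Lipschitz $\vp\ge0$
\begin{equation}\label{gris}
\int_K\vp|\na^2Z|^2+\na\vp\cdot\na^2Z\,\na Z\le\int_K\vp(\De Z)^2+\De Z\,\na\vp\cdot\na Z .
\end{equation}
For smooth $K$, this follows by integrating $\dv(\vp(\na^2Z\,\na Z-\De Z\,\na Z))$, since the boundary term is nonpositive. It passes to the limit along the approximation by smooth convex sets in \cite{Gr}, in which $\na^2Z$ converges weakly and $\na Z$, $\De Z$ converge strongly in $L^2$.

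Taking $Z=v_s$ and $K=\Si\cap B_M$ with $M$ large, we get $v\in H^2_{loc}(U)$. For bounded $\vp\in H^1(\Si)$ with compact support in $U$, define
\[
\cB(\vp)=-\int_D\na\vp\cdot\na P .
\]

\begin{lem}\label{Lboch}
Let $\vp\ge0$ be as above.
\begin{enumerate}
\item[(i)] $\cB(\vp)\ge\int\vp|H|^2$. In particular, $\cB$ is monotone.
\item[(ii)] If $z\in L$, then $\cB(\vp)=-\int\na\vp\cdot\na\frac12|\xi-z|^2$.
\item[(iii)] If $\Phi\in C^{1,1}$ is convex and nondecreasing, then $-\int\na\vp\cdot\na\Phi(Q)\ge\frac1N\cB(\vp\,\Phi'(Q)/Q)$.
\end{enumerate}
\end{lem}

\begin{proof}
By density we may take $\vp$ Lipschitz in (i) and (ii).

(i) Use \eqref{gris} with $Z=v_s$ and $s$ small. The right-hand side vanishes because $\int\na v\cdot\na\vp=N\int\vp$. It remains to note that $|H|^2=|\na^2v|^2-N$.

(ii) We have $\frac12|\xi-z|^2-P=[(x-z)\cdot\na v-2v]+[v+\frac12|x-z|^2]$. Both brackets are weakly harmonic in $U$ with zero Neumann data. For the second, this is because $x-z$ is tangent to $\pa\Si$. The first is the derivative at $t=1$ of the family of solutions $t^{-2}v(z+t(x-z))$.

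(iii) The left-hand side equals $\cB(\vp\Phi'/Q)+\int\vp\,(\Phi''Q^{-2}-\Phi'Q^{-3})|\na P|^2$. Since $H$ is trace free, $|\na P|^2\le\frac{N-1}N|H|^2Q^2$; this is the observation of Stein and Weiss \cite{SW}. Now apply (i).
\end{proof}

Let $\Phi\ge0$ be convex and nondecreasing; by approximation we may suppose it smooth. Combine (iii) with \eqref{lim}, first for $\psi'=1$ and then for $\psi'(\tau)=(1-\tau/t)_+$. This gives
\begin{equation}\label{sub}
N\int_D\Phi(Q)\le\int_\Ga\Phi(g)g,\qquad \int_{\{0<v<t\}}\Phi(Q)|\na v|^2\le t\int_\Ga\Phi(g)g\quad(t>0).
\end{equation}
As $v\les1$, it follows that $\int_D\Phi(Q)Q^2\les\int_\Ga\Phi(g)g$. The choices $\Phi=(Q-1)_+^2/Q$ and $\Phi=(Q-1)_+$ yield
\begin{equation}\label{big}
\int_D(Q-1)_+^2+\int_{\{Q>2\}}Q^2\les\de^2,\qquad\int_D(Q^2-1)_+\les\ve .
\end{equation}

Our substitute for $\int_Dv|H|^2$ is
\[
A=\int_\Ga\Phi_0(g)g-N\int_D\Phi_0(Q),\qquad \Phi_0(Q)=\tfrac12(Q^2-1)-\tfrac12(Q-1)_+^2 .
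\]
The function $\Phi_0$ is convex and nondecreasing, and $\Phi_0'(Q)/Q=w:=\min\{1,1/Q\}$. By Lemma \ref{Lboch} and \eqref{lim},
\begin{equation}\label{A}
\int_Dvw|H|^2\le\limsup_{s\to0}\cB(v_sw)\le NA .
\end{equation}
Moreover $0\le\Phi_0(g)g-\frac12(g^2-1)\le(g-1)^2$. Hence, by \eqref{big},
\begin{equation}\label{A2}
2A=\int_\Ga(g^2-1)-N\int_D(Q^2-1)+O(\de^2).
\end{equation}

\begin{lem}[Trace estimate]\label{Ltrace}
Let $z\in L$ and $S=\frac12|\xi-z|^2$. Let $F=\hat F(P,S)$ or $F=\hat F(P)$, where $\hat F$ is smooth with compact support. Then
\[
\Big|\int_\Ga Fg-N\int_DF\Big|\le C(N,\hat F)\,A .
\]
\end{lem}

\begin{proof}
Where derivatives of $\hat F$ occur, we have $w\ge c$, $|\na P|\le C|H|$ and, in the first case, $|\na S|\le C|H|$. By Lemma \ref{Lboch}(ii),
\[
\Big|-\int\na v_s\cdot\na F-\cB\big(v_s(\hat F_P+\hat F_S)\big)\Big|\le C\int vw|H|^2 .
\]
By monotonicity, $|\cB(v_s(\hat F_P+\hat F_S))|\le C\cB(v_sw)$. Conclude by \eqref{lim} and \eqref{A}.
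\end{proof}

\begin{lem}[Localized Pohozaev identity]\label{Lpoh}
Let $y_1,\dots,y_J\in L$ and $M\ge1$ be such that the balls $B_{2M}(y_j)$ are disjoint. Let $X=\sum_j\zeta(|x-y_j|/M)(x-y_j)$, where $\zeta$ is a fixed cutoff with $\zeta=1$ on $[0,1]$ and $\zeta=0$ on $[2,\infty)$. Then
\[
N\int_D(Q^2-1)=\int_\Ga(g^2-1)X\cdot\nu+O\Big(\de^2+\Big|D\setminus\bigcup_jB_M(y_j)\Big|\Big).
\]
\end{lem}

\begin{proof}
The field $X$ is tangent to $\pa\Si$. Test the equation with $\theta_sX\cdot\na v$ and integrate the term $\theta_sX\cdot\na|\na v|^2$ by parts. Let $s\to0$, using Lemma \ref{Lgreen}, and add $\int_D\dv X=\int_\Ga X\cdot\nu$. We obtain
\[
\int_D(|\na v|^2-2Nv+1)\dv X-2\na v\cdot DX\,\na v=\int_\Ga(1-g^2)X\cdot\nu .
\]
On $\bigcup B_M(y_j)$ the integrand is $(N-2)|\na v|^2-2N^2v+N$, and elsewhere it is $O(1+Q^2)$. Since $\int|\na v|^2=N\int v$, the integral of the former expression over $D$ is $-N\int_D(Q^2-1)$. The error is controlled by \eqref{big}.
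\end{proof}

\section{Rough closeness to a union of sectors}\label{S3}

We shall use twice the following fact. Let $\al\ge0$ be nonincreasing on $[0,a]$, and let $F\ge0$. Then
\begin{equation}\label{ode}
\al^{\frac{N-1}N}\le-K\al'+F\ \text{ a.e.},\quad 2NK\al(0)^{\frac1N}\le a\quad\Longrightarrow\quad\al(a)^{\frac{N-1}N}\le\frac2a\int_0^aF .
\end{equation}
To see this when $\al(a)>0$, divide by $\al^{(N-1)/N}$ and integrate. The next lemma is an integral form of the nondegeneracy property of Alt and Caffarelli \cite{AC}.

\begin{lem}\label{Ltail}
There is $\eta_0>0$ with the following property. If $K$ is closed, $d=\dist(\cdot,K)$ and $|D\setminus K|\le\eta_0$, then $|D\cap\{d>1\}|\les\de^2$. If $\la^{-1}\le g\le\la$ and $\eta_0$ is small in terms of $\la$ too, then $D\subset\{d\le1\}$.
\end{lem}

\begin{proof}
Let $\al(s)=|D\cap\{d>s\}|$. For a.e.\ $s$, \eqref{iso} and \eqref{green} give
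\[
\al^{\frac{N-1}N}\les|\Ga\cap\{d>s\}|-\al',\qquad\int_{\Ga\cap\{d>s\}}g\le N\al+\int_{D\cap\{d=s\}}|\na v| .
\]
Use $1\le2g+4(g-1)^2$ and $|\na v|\le2+Q\one_{\{Q>2\}}$, and absorb the term $N\al$, as we may for small $\eta_0$. This gives the inequality in \eqref{ode} on $[0,1]$, with $\int F\les\de^2$ by \eqref{big}.

If $\la^{-1}\le g\le\la$, then $Q\le\la$ by \eqref{sub} with $\Phi=(Q-\la)_+$. In this case we can take $F=0$.
\end{proof}

\begin{lem}\label{Lclus}
If $\ve$ is small, there are $J\les1$, $M\les1$ and $y_1,\dots,y_J\in L$ as in Lemma \ref{Lpoh} with $|D\setminus\bigcup B_M(y_j)|\les\de^2$. Moreover,
\begin{equation}\label{rough}
A+\int_D|Q^2-1|\les\ve .
\end{equation}
\end{lem}

\begin{proof}
\emph{Step 1.} Tile $\RR^N$ by closed unit cubes $I$. The Sobolev inequality, applied to $\one_D$ times cutoffs, gives
\[
\sum_I|D\cap I|^{\frac{N-1}N}\les|\Ga|+|D|\les1 .
\]
For a small $\eta_1>0$, the cubes with $|D\cap I|<\eta_1$ therefore carry volume at most $C\eta_1^{1/N}\le\min\{\eta_0,V/2\}$. The union $K$ of the other cubes is nonempty and consists of at most $\Theta/\eta_1$ cubes. Lemma \ref{Ltail} applies to $K$. This step does not need $\ve$ to be small.

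\emph{Step 2.} We claim that $K$ lies within a bounded distance of $L$. We may assume $\Si\ne\RR^N$. Fix $\Theta'\in(\Theta,\Theta_*)$.

For a unit vector $e\in\ol\Si\cap L^\perp$, choose a compact set $W\subset(\Si+\RR e)\cap B_1$ with $|W|\ge\Theta'$. The open sets $\Si-se$ increase to $\Si+\RR e$. So there is $s>0$ with $W+se'\subset\Si$ for all $e'$ near $e$. Hence $x+W\subset\Si$ for each $x\in\Si$ whose projection on $L^\perp$ has length at least $s$ and direction near $e$. By compactness in $e$, one such $W$ works on any set of given diameter that is far enough from $L$.

Let $K'$ be a component of $\{d\le3\}$, where $d=\dist(\cdot,K)$. Its diameter is bounded. Suppose that it is far from $L$. By convexity, $E+tW\subset\Si\cap(E+tB_1)$ for compact $E\subset\Si\cap K'$ and $0<t\le1$. As in the usual proof of the isoperimetric inequality, the Brunn--Minkowski inequality and the coarea formula then give
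\[
N|W|^{1/N}\|F\|_{L^{N/(N-1)}(\Si)}\le|DF|(\Si)
\]
for $F\in BV(\Si)$ supported in the interior of $K'$.

Take $F=\vp\one_D$ with $\vp=\min\{1,(2-d)_+\}\one_{K'}$, and let $a=|D\cap K'\cap\{d\le1\}|\in[\eta_1,\Theta]$. By Step 1, \eqref{green} and \eqref{big},
\[
|DF|(\Si)\le\int_\Ga\vp g+C\ve\le Na+C\ve .
\]
Thus $(\Theta')^{1/N}\le\Theta^{1/N}+C\ve$, which is false for small $\ve$. This proves the claim.

\emph{Step 3.} Cover $\{d\le1\}$ by boundedly many balls $B_M(y_j)$ with $y_j\in L$ and $M\les1$. If two of the doubled balls meet, discard one of them and replace $M$ by $5M$. This stops after boundedly many steps. Lemma \ref{Lpoh} now gives $\int_D(Q^2-1)=O(\ve)$, and \eqref{rough} follows from \eqref{A2} and \eqref{big}.
\end{proof}

\begin{prop}\label{Prough}
Let $\gamma>0$ be small. If $\ve$ is small in terms of $\gamma$, there are $m\ge1$ and $a_1,\dots,a_m\in L$, with mutual distances at least $2$, such that $\bar v=\frac12\sum_i(1-|x-a_i|^2)_+$ satisfies
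\begin{gather}
\|v-\bar v\|_{H^1(\Si)}+|D\,\triangle\,(\Si\cap\{\bar v>0\})|\le\gamma,\label{close1}\\
|\Si\cap\{|v-\bar v|>1/32\}|\les\de^2 .\label{close2}
\end{gather}
If $\Theta<\Theta_1$, then $m=1$.
\end{prop}

\begin{proof}
It suffices to prove \eqref{close1} along a subsequence of any sequence $D_n$ with $\ve_n\to0$. We may assume that $J$ and $M$ are constant. Fix $j$ and translate by $-y_j$, which leaves $\Si$ invariant. Along a subsequence, $v_n\to v_\infty$ weakly in $H^1(\Si\cap B_{2M})$ and strongly in $L^2$. The limit vanishes outside $B_M$. By \eqref{big}, $|\na v_\infty|\le2$ and $|\na v_n|^2$ is equi-integrable.

Let $\vp$ be Lipschitz and supported in $\{v_\infty>2\tau\}$, $\tau>0$. Test the equation for $v_n$ with $\vp\min\{1,v_n/\tau\}$. Since $|\{v_n<\tau\}\cap\operatorname{supp}\vp|\to0$, we get
\begin{equation}\label{limeq}
\int\na v_\infty\cdot\na\vp=N\int\vp .
\end{equation}
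Taking $\vp=(v_\infty-t)_+$ and letting $t\to0$ gives $\int|\na v_\infty|^2=N\int v_\infty$. Sum over $j$ and compare with the same identity for $v_n$. This shows that the convergence is strong in $H^1$.

By \eqref{rough}, $\one_{D_n}\to|\na v_\infty|^2+2v_\infty$ in $L^1$. So this limit is the characteristic function of $\{v_\infty>0\}$. Taking its Laplacian, we find $\na^2v_\infty=-I$ in $\Si\cap\{v_\infty>0\}$. On each component of this set, $v_\infty=\frac12(1-|x-a|^2)$ for some $a$. The component is open and closed in the convex set $\Si\cap B_1(a)$, so it is equal to it.

Now \eqref{limeq} says that $(x-a)\cdot\na\one_\Si=0$ in $B_1(a)$. Thus $\Si$ is a cone with vertex $a$ inside $B_1(a)$. It follows that $a\in\ol\Si$ and that the component has volume $|(\Si+\RR a)\cap B_1|$. This volume is at most $\Theta<\Theta_*$, so $a\in L$. Disjoint sectors centered on $L$ have volume $V$ each and centers at distance at least $2$. This proves \eqref{close1} and the last assertion.

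For \eqref{close2}, let $\al(t)=|\Si\cap\{|v-\bar v|>1/64+t\}|$ for $0\le t\le1/64$. Then $\al(0)\les\gamma^2$. Since $|\na(v-\bar v)|\le3+Q\one_{\{Q>2\}}$, the coarea formula and \eqref{iso} give the inequality in \eqref{ode} with $\int F\les\int_{\{Q>2\}}Q\les\de^2$.
\end{proof}

\section{Sharp stability in terms of an $L^2$-pseudodistance: proof of Theorems \ref{T1} and \ref{T2}}\label{S4}

The left-hand sides in both theorems are bounded if $m=1$ and $z=0$. So we may assume that $\ve$ is small and apply Proposition \ref{Prough} with a small fixed $\gamma$. Let $K_i=\Si\cap B_{3/4}(a_i)$. By \eqref{close2},
\begin{equation}\label{core}
|K_i\cap\{v<1/8\}|+\Big|\{v\ge3/8\}\setminus\bigcup_jB_{0.56}(a_j)\Big|\les\de^2 .
\end{equation}
Fix a smooth function $\kappa=\kappa(P)\in[0,1]$ with $\kappa=1$ for $Q\le2$, $\kappa=0$ for $Q\ge3$, and $(\kappa')^2\les1-\kappa$.

\begin{lem}\label{Lcent}
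There are $z_i\in L$ with $|z_i-a_i|\le1/200$ and $\int_{K_i}|\xi-z_i|^2\les A+\de^2$.
\end{lem}

\begin{proof}
Let $\eta=\theta(16v-1)\,\kappa\,(\xi-a_i)\in H^1(K_i)$. We have $|\na\eta|^2\les vw|H|^2+\one_{\{v<1/8\}}$. So $\int_{K_i}|\na\eta|^2\les A+\de^2$, by \eqref{A} and \eqref{core}.

Let $b$ be the mean of $\eta$ on $K_i$. Since $\eta\cdot\nu=0$ on $\pa\Si\cap B_{3/4}(a_i)$, the Poincar\'e and trace inequalities on the fixed sector $K_i$ give
\[
\int_{K_i}|\eta-b|^2+\int_{\pa\Si\cap B_{3/4}(a_i)}|b\cdot\nu|^2\les A+\de^2 .
\]
The last integral is a quadratic form in $b$ that vanishes exactly on $L$. We may therefore replace $b$ by its projection on $L$. Also $|b|\les\gamma$, by \eqref{close1}. Put $z_i=a_i+b$. Then $\xi-z_i=\eta-b$ outside $\{v<1/8\}\cup\{Q>2\}$, and this set contributes $O(\de^2)$ by \eqref{big} and \eqref{core}.
\end{proof}

Fix a smooth nonincreasing $\chi$ with $\chi(s)=1-s$ near $0$ and $\chi(s)=0$ for $s\ge1/4$. Given $z_i\in L$ with $|z_i-a_i|\le1/100$, define on $D\cup\Ga$
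\[
\chi_i=\kappa\,\chi(|\xi-z_i|^2),\qquad\Psi=1-\sum_i\chi_i .
\]
We extend $\chi_i$ by zero to the rest of $\Si$. At most one $\chi_i$ is nonzero at each point. Hence
\begin{equation}\label{Psi}
\min_i\min\{1,|\xi-z_i|^2\}\les\Psi\le1-\chi_j\les|\xi-z_j|^2+\one_{\{Q>2\}}\quad\text{for each } j .
\end{equation}
Since also $1-\kappa\le\Psi$, we have $|\na\chi_i|\les\sqrt\Psi\,|H|\one_{\{Q\le3\}}$. Therefore, by \eqref{A},
\begin{equation}\label{dchi}
\int_Dv|\na\chi_i|(1+|\na v|)\les\Big(A\int_D\Psi\Big)^{1/2}.
\end{equation}

For $\tau\in[3/8,7/16]$ let
\[
\psi(t)=\tfrac1N\big[(1-2\min\{t,\tau\})^{-N/2}-1\big].
\]
Then $(1-2t)\psi'-N\psi=1$ for $t<\tau$. For $F=\Psi$ or $F=\chi_i$, the function $\psi(v)F$ is an admissible test function by \eqref{A}. Using $|\na v|^2=1-2v+(Q^2-1)$, we obtain the Hardy-type identity
\begin{equation}\label{hardy}
\int_DF=(1-2\tau)^{-N/2}\int_{\{v\ge\tau\}}F+\int_{\{0<v<\tau\}}F\psi'(v)(1-Q^2)-\int_D\psi(v)\na F\cdot\na v .
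\end{equation}

\begin{lem}\label{Lexc}
Let $E=\int_\Ga\min_i\min\{1,|x-z_i-\nu|^2\}$. Then
\[
E+\int_D\Psi\les A+\de^2+\sum_i\int_{K_i}|\xi-z_i|^2 .
\]
\end{lem}

\begin{proof}
Call the right-hand side $A'$. Use \eqref{hardy} with $F=\Psi$ and $\tau=3/8$. The first term on the right is $O(A')$, by \eqref{core}, \eqref{Psi} and \eqref{big}. The third is $O((A\int\Psi)^{1/2})$, by \eqref{dchi}.

For the second, choose $c=c(N)\in(0,1)$ with $c\psi'\le1/2$. The set $\{Q^2\ge1-c\}$ contributes at most $\frac12\int\Psi$. Apply Lemma \ref{Ltrace} to a cutoff $\hat F(P)$ equal to $1$ for $Q^2\le1-c$ and to $0$ for $Q^2\ge1-c/2$. It gives $|D\cap\{Q^2<1-c\}|\les A+\de^2$. Altogether, $\int_D\Psi\les A'$.

Next, $\int_\Ga g=N|D|$, so Lemma \ref{Ltrace} applied to each $\chi_i$ gives $\int_\Ga\Psi g\les A'$. On $\Ga$ we have $\xi=x-g\nu$, and $|\Ga\cap\{g<1/2\}|\le4\de^2$. By \eqref{Psi}, $E\les\int_\Ga\Psi g+\de^2$.
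\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
Here $m=1$. With $z=z_1$ from Lemma \ref{Lcent}, we have $E\les A+\de^2$. By \eqref{close1} and Lemma \ref{Ltail}, $|D\setminus B_3(z)|\les\de^2$. Lemma \ref{Lpoh} with the single ball $B_3(z)$, together with \eqref{A2}, gives
\[
2A=\int_\Ga(g^2-1)(1-X\cdot\nu)+O(\de^2).
\]
Where $|x-z-\nu|<1$ we have $1-X\cdot\nu=-(x-z-\nu)\cdot\nu$. Elsewhere $1-X\cdot\nu$ is bounded. Since $|g^2-1|\le2|g-1|+(g-1)^2$, we get $A\les\de\sqrt E+\de^2$. Hence $E\les\de^2$.
\end{proof}

For Theorem \ref{T2} we first adjust the centers. Let $\omega=\Si\cap\mathbb S^{N-1}$.

\begin{lem}\label{LL1}
The points $z_i\in L$ can be chosen so that $|z_i-a_i|\le1/100$ and, with $K_i'=\Si\cap B_{3/5}(z_i)$,
\begin{equation}\label{L1}
E+\int_D\Psi+\int_{K_i}|\xi-z_i|^2+\int_{K_i'}|h_{z_i}|\les\ve .
\end{equation}
\end{lem}

\begin{proof}
Start from the points of Lemma \ref{Lcent}. By \eqref{rough} and Lemma \ref{Lexc}, the first three terms are $O(\ve)$. Fix $i$, translate $z_i$ to the origin, and write $h=h_{z_i}$, $x=r\sigma$ and $G=\Si\cap B_{7/10}$.

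By \eqref{k}, \eqref{rough} and \eqref{core}, $\int_G|k_{z_i}|\les\ve$. Put $\phi(\sigma)=2h(\sigma/2)$. Integrating the last identity in \eqref{k} along rays gives
\begin{equation}\label{hom}
\int_G|h-r\phi(\sigma)|\les\ve .
\end{equation}
On $\Ga\cap G$ we have $|x-z_j-\nu|\ge1/4$ for all $j$. So $|\Ga\cap G|\les E\les\ve$, and hence $\int_{\Ga\cap G}g\les\ve$. By \eqref{green} and density, every bounded $\vp\in H^1(\Si)$ supported in $B_{7/10}$ satisfies
\begin{equation}\label{weak}
\Big|\int_\Si\na h\cdot\na\vp\Big|\le\Big(\int_{\Ga\cap G}g+N|G\setminus D|\Big)\|\vp\|_\infty\les\ve\|\vp\|_\infty .
\end{equation}

Let $\mathcal K$ be the kernel of $\De_\omega+N-1$ with Neumann conditions. We claim that $\mathcal K=\{b\cdot\sigma:b\in L\}$, as in Obata's theorem. If $Y\in\mathcal K$, then $Z=rY$ is harmonic with zero Neumann data. Apply \eqref{gris} to $Z$ times a radial cutoff, with a radial $\vp$ supported where the cutoff equals $1$. Since $\na^2Z\,x=0$, we get $\na^2Z=0$. Thus $Z=b\cdot x$, and the Neumann condition means that $b\in L$.

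Let $F\perp\mathcal K$ with $\|F\|_\infty\le1$. By the Fredholm alternative and Moser iteration, the Neumann problem $-\De_\omega Y-(N-1)Y=F$ has a solution with $\|Y\|_\infty\les1$. Fix $0\le\beta\in C_c^\infty(1/3,2/3)$, $\beta\not\equiv0$. Then $\vp=\beta(r)Y(\sigma)$ has zero Neumann data and
\[
\De\vp=\Big(\beta''+\frac{N-1}r\beta'-\frac{N-1}{r^2}\beta\Big)Y-\frac\beta{r^2}F .
\]
The bracket has zero integral against $r^N\,dr$. So \eqref{hom} and \eqref{weak} give $|\int_\omega\phi F|\les\ve$. By duality, $\phi$ is within $O(\ve)$ of $\mathcal K$ in $L^1(\omega)$. Thus $\int_G|h-b\cdot x|\les\ve$ for some $b\in L$.

Testing $\na h-b$ against a fixed bump function in $G$ gives $|b|\les\|\na h\|_{L^2(G)}+\ve\les\sqrt\ve$. Replace $z_i$ by $z_i+b$. This turns $h$ into $h-b\cdot x+|b|^2/2$ and preserves the bound on the third term in \eqref{L1}. Lemma \ref{Lexc} then applies again.
\end{proof}

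\begin{proof}[Proof of Theorem \ref{T2}]
Take the centers of Lemma \ref{LL1}. Since $\sum\chi_i=1-\Psi$ in $D$ and $\int_D\Psi\les\ve$, it suffices to prove, for each $i$, that
\begin{equation}\label{two}
\int_D\chi_i=V+O(\ve),\qquad\int_{D\setminus B_1(z_i)}\chi_i\les\ve .
\end{equation}
Indeed, these imply that $|D|-mV$, $|D\setminus\bigcup B_1(z_i)|$ and $|(\Si\cap B_1(z_i))\setminus D|$ are all $O(\ve)$.

Write $h=h_{z_i}$, $x=z_i+r\sigma$ and $v_0=\frac12(1-r^2)$, so that $h=v-v_0$. Use \eqref{hardy} with $F=\chi_i$. Its last two terms are $O(\ve)$, by \eqref{rough} and \eqref{dchi}. By \eqref{core}, \eqref{Psi} and \eqref{L1} we then have
\[
(1-2\tau)^{N/2}\int_D\chi_i=|K_i'\cap\{v\ge\tau\}|+O(\ve).
\]
Integrate over $\tau\in[3/8,7/16]$. Replacing $v$ by $v_0$ changes the result by at most $\int_{K_i'}|h|\les\ve$. Since $|K_i'\cap\{v_0\ge\tau\}|=V(1-2\tau)^{N/2}$, the first claim in \eqref{two} follows.

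For $1/2\le r\le1$ let $G=\chi_ih_+/r$. In this region $h_+\le v$, so $G\in W^{1,1}$. By \eqref{k},
\[
\int|\pa_rG|\les\int\chi_i\big(|\xi-z_i|^2+|Q^2-1|\big)+\int v|\na\chi_i|\les\ve .
\]
Also $\int_{\{1/2<r<3/5\}}G\les\ve$ by \eqref{L1}. Therefore
\begin{equation}\label{ray}
\sup_{1/2\le r\le1}\int_\omega(\chi_ih_+)(z_i+r\sigma)\,d\sigma\les\ve .
\end{equation}
On $\{\chi_i>0,\ r>1\}$ we have $|\xi-z_i|\le1/2$ and $Q\le3$. Hence $\pa_rv\le-1/2$ and $r\le4$ there. Integrating by parts along rays, and using that $v=h_+$ at $r=1$, we get
\[
\int_{\{r>1\}}\chi_i\les-\int_\omega\int_1^\infty\chi_i\,\pa_rv\,dr\,d\sigma\les\int_\omega(\chi_ih_+)(z_i+\sigma)\,d\sigma+\int v|\na\chi_i|\les\ve .\qedhere
\]
\end{proof}

When $m=1$, the estimates \eqref{L1}, \eqref{two} and \eqref{ray} also give
\begin{equation}\label{dist}
|D\cap\{h_{z_1}>t\}|\les\ve(1+1/t)\qquad(t>0).
\end{equation}

\section{Stability estimates in terms of $\rho_e-\rho_i$: proof of Theorem \ref{T3}}\label{S5}

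In this section the constants may also depend on $\la$. Recall that $Q\le\la$. The function $f^{**}$ is nonincreasing and $sf^{**}(s)$ is nondecreasing. Since $|\Ga|\les1$, we have $\ve\les f^{**}(1)\le\cN$.

\begin{proof}[Proof of Theorem \ref{T3}]
By Step 1 of Lemma \ref{Lclus} and the last part of Lemma \ref{Ltail}, $D$ is covered by boundedly many balls of bounded radius. Being connected, it has bounded diameter. We may therefore assume that $\ve$ is small. Take $z=z_1$ from Lemma \ref{LL1}, translate it to the origin, and write $h=h_z$.

\emph{The outer radius.} Let $T=\sup_Dh$. On $\Ga$ we have $x\cdot\nu\le|x|\le\frac12(1+|x|^2)=1+h$. By \eqref{green}, for Lipschitz $\vp\ge0$,
\begin{equation}\label{robin}
\int_D\na h\cdot\na\vp=\int_\Ga(x\cdot\nu-g)\vp\le\int_\Ga(T+f)\vp .
\end{equation}
We apply Talenti's method to this inequality. For $0<t<T$ let
\[
\al(t)=|D\cap\{h>t\}|,\qquad a(t)=\cH^{N-1}(D\cap\{h=t\}),\qquad b(t)=|\Ga\cap\{h>t\}| .
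\]
For a.e.\ $t$, \eqref{robin}, \eqref{green} and \eqref{iso} give, respectively,
\[
\int_{D\cap\{h=t\}}|\na h|\le b\,(T+f^{**}(b)),\qquad \la^{-1}b\le N\al+\la a,\qquad\al^{\frac{N-1}N}\les a+b .
\]
When $\al$ is small, the last two inequalities imply $b+\al^{(N-1)/N}\les a$. Put $\ell=\al^{1/N}$. By the Cauchy--Schwarz inequality and the monotonicity properties of $f^{**}$,
\[
a^2\le-\al'\int_{D\cap\{h=t\}}|\na h|\les-\al'\,a\,\big(T+f^{**}(\ell^{N-1})\big).
\]
Since $\ell^{N-1}\les a$, this yields $1\le-C\ell'\,(T+f^{**}(\ell^{N-1}))$.

By \eqref{dist}, there is $t_0\les\ve$ such that $\ell(t_0)$ is as small as required above and $C\ell(t_0)\le1/2$. If $T>t_0$, integration over $(t_0,T)$ gives $T-t_0\le T/2+C\cN$. In either case $T\les\cN$. As $\frac12(\rho_e^2-1)\le T$, we obtain $\rho_e-1\les\cN$.

\emph{The inner radius.} We may assume $\rho_i<1$. The functions $v$ and $\bar v$ are $\la$-Lipschitz, so \eqref{close1} makes them uniformly close. Thus $\rho_i\ge3/4$ and $\Si\cap B_{\rho_i}\subset D$. By comparison, $v\ge\frac12(\rho_i^2-|x|^2)$ in this sector, so $\ol\Si\cap B_{\rho_i}\subset U$.

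In the same sector, $h$ is a solution and $q=(Q-1)_+$ is a subsolution of the homogeneous Neumann problem for the Laplacian (Lemma \ref{Lboch}). Moser's local maximum principle holds up to $\pa\Si$ with uniform constants, because its proof uses only the Sobolev inequality in $\Si$. In particular, $|h|\les\ve$ in $\Si\cap B_{1/2}$, by \eqref{L1}.

Let $x_0=\rho_ie_0\in\ol\Ga$ with $|e_0|=1$. For $0<\ell\le1/2$ put $x_\ell=(\rho_i-\ell)e_0$. We claim that
\begin{equation}\label{qpt}
\sup_{\Si\cap B_{\ell/2}(x_\ell)}q\les\ell^{-N}\int_{\Si\cap B_\ell(x_\ell)}q\les f^{**}(\ell^{N-1}).
\end{equation}
The first inequality is the local maximum principle. For $\ell\ge1/(8\la)$, the second follows from $\int_Dq\les\ve$.

For smaller $\ell$, we have $v<2\la\ell\le1/4$ in $\Si\cap B_\ell(x_\ell)$. Hence $|\na v|^2\ge1/2$ at the points of this set where $q>0$. Let $c=f^*(\ell^{N-1})$. The second inequality in \eqref{sub}, with $\Phi=(Q-1-c)_+$ and $t=2\la\ell$, gives
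\[
\int_{\Si\cap B_\ell(x_\ell)}q\les c\,\ell^N+\ell\int_\Ga(f-c)_+=\ell^Nf^{**}(\ell^{N-1}).
\]
This proves \eqref{qpt}.

By \eqref{k}, $\pa_r(h/r)\ge-Cq$ for $1/2\le r<\rho_i$. Let $s>0$ be small and let $e\in\omega$ satisfy $|e-e_0|<s/2$. Integrate along the ray through $e$, from $r=1/2$ to $r=\rho_i-s$, and use \eqref{qpt}. Letting $s\to0$, we find
\[
\frac{\rho_i^2-1}{2\rho_i}=\frac{h(x_0)}{\rho_i}\ge-C\ve-C\cN .
\]
Hence $1-\rho_i\les\cN$, and the proof is complete.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C}]
We have $f^{**}(s)\le\min\{\la,\de_ps^{-1/p}\}$. Integrating this bound settles every case except $p=N-1\ge2$. In that case we may assume $\de_p<1/2$, and we split the integral at $\ell=\de_p$. The inequalities of H\"older and Hardy give
\[
\cN\le\la\de_p+\|f^{**}\|_{L^p}\Big(\int_{\de_p}^1\frac{d\ell}\ell\Big)^{1-1/p}\les\de_p\,[\log(1/\de_p)]^{1-1/p}.
\]
For the last assertion take $\la=2$.
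\end{proof}

\section{Additional remarks}\label{S6}

In the examples below $R$ tends to $1$, and $|R-1|\les\|g-1\|_{L^1(\Ga)}$. Rescaling to $R=1$ therefore does not affect the conclusions.

\subsection{The volume thresholds}
If $L\ne\{0\}$, two distant sectors centered on $L$ have volume $2V$ and $\de=0$. So Theorem \ref{T1} fails for $\Theta\ge2V$. We now show that Theorems \ref{T1} and \ref{T2} both fail for $\Theta>\Theta_*$.

Choose $e\in\ol\Si\setminus L$ with $\Theta'=|(\Si+\RR e)\cap B_1|<\Theta$. As $t\to\infty$, the convex sets $K_t=(\Si-te)\cap B_2$ increase to $(\Si+\RR e)\cap B_2$. Let $\phi$ be smooth, radial and nonincreasing, equal to $\frac12(1-|x|^2)$ in $B_{3/2}$ and constant near $\pa B_2$. Solve the Neumann problem
\[
\De Z_t=\De\phi+c_t\one_{\{|x|>3/2\}}\ \text{ in }K_t,\qquad Z_t(0)=\tfrac12 ,
\]
where $c_t\to0$ is fixed by the compatibility condition.

On a bounded convex domain, Maz'ya \cite{Ma} bounds the gradient of a Neumann solution in terms of the sup norm of its Laplacian, the volume, and the relative isoperimetric constant. So the $Z_t$ are uniformly Lipschitz. Their limit solves the same Neumann problem as $\phi$, and the energies converge. Hence $Z_t-\phi\to0$ uniformly and in $H^1(K_t)$.

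Fix a small $\sigma>0$. For large $t$, the coarea formula gives
\[
\int_0^\sigma\int_{\{Z_t=s\}}(|\na Z_t|-1)^2\,dS\,ds\les\sigma^3 .
\]
So for some $s\in(0,\sigma)$ the set $te+\{Z_t>s\}$ is admissible, has volume $\Theta'+O(\sigma)$, and satisfies $\|g-1\|_{L^2}\les\sigma$. Its distance from $L$ is as large as we wish.

\subsection{The rates}
Let $\Si=\RR^N$. Ellipsoids close to a ball show that no rate can be better than linear.

For the other rates in Corollary \ref{C}, let $t\to0$, $a=t/\log(1/t)$, $|e|=1$ and $y_s=(1+s)e$. Take $v=\frac12(1-|x|^2)+\gamma h$ and $D=\{v>0\}\cap B_{1+t/2}$, where $\gamma$ is small and fixed and $h$ is one of the harmonic functions listed below.

In each case $0<h\les t$ and $|\na h|\les1$ in $B_{1+t/2}$. Thus $\Ga$ is a radial graph, and $1/2\le g\le2$. The height of the graph is comparable to $t$ at $e$ and is $o(t)$ away from $e$. So $\rho_e-\rho_i\ge ct$ for every center. By \eqref{k}, $g^2-1=\gamma^2|\na h|^2-2\gamma(x\cdot\na h-h)$ on $\Ga$. With $d=t+|x-e|$, this gives the following bounds.
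\begin{itemize}
\item For $N\ge3$ and $h=t^{N-1}|x-y_t|^{2-N}$, we have $|g^2-1|\les t^Nd^{-N}+t^{N-1}d^{2-N}$. Hence $\de_p^p\les t^{N-1}$ for $1\le p<\infty$.
\item For $N\ge3$ and $h=a\int_t^1s^{N-3}|x-y_s|^{2-N}\,ds$, we have $|g^2-1|\les a/d$. Hence $\de_{N-1}\les a\,[\log(1/t)]^{1/(N-1)}$.
\item For $N=2$ and $h=a\log(3/|x-y_t|)$, we have $|g^2-1|\les a\,(td^{-2}+\log(4/d))$. Hence $\de_1\les a$.
\end{itemize}
These match the three nonlinear rates.

\subsection{Necks}
Theorem \ref{T2} bounds the boundary integral $E$ by $C\de$ for small $\de$, whereas Theorem \ref{T1} bounds it by $C\de^2$. For $m\ge2$ the weaker bound cannot be improved, at least in the plane.

We use the harmonic function of Hauswirth, H\'elein and Pacard \cite{HHP},
\[
Z=t\operatorname{Re}\cosh\zeta,\qquad x_1+ix_2=t(\zeta+\sinh\zeta),\qquad\zeta=a+ib,\quad|b|<\pi/2 .
\]
Let $v=Z-|x|^2/2$ and $D=\{v>0\}$. As $t\to0$, the sets $D$ stay bounded and converge in measure to the two unit disks centered at $(\pm1,0)$. Since $Z_{x_1}-iZ_{x_2}=\tanh(\zeta/2)$, we have
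\[
1-|\na Z|^2=\frac{2\cos b}{\cosh a+\cos b},\qquad x\cdot\na Z-Z=t\operatorname{Re}\big(\zeta\tanh(\zeta/2)-1\big)=t(|a|+O(1)).
\]
On $\Ga$, the equation $2t\cosh a\cos b=|x|^2$ gives $\cos b\les t\cosh a$, and $|x|$ is comparable to $t\cosh a$. Therefore
\[
g^2=|\na Z|^2-2(x\cdot\na Z-Z)=1-2t\log(1/t)+O\big(t(1+|\log|x||)\big).
\]
In particular $g\to1$ uniformly, so $|\Ga\cap B_r|\les r$ by \eqref{green}. It follows that $\|g-R\|_{L^2(\Ga)}\les t$.

On the other hand, $\Ga/t$ converges locally in $C^1$ to the catenaries $x_2=\pm(\pi/2+\cosh x_1)$. So $\nu$ is almost vertical on an arc of length $ct$ near the origin. The centers in Theorem \ref{T2} must converge to $(\pm1,0)$, so $|x-z_i-\nu|\ge1$ on this arc. Hence $E\ge ct\ge c'\de$.

\begin{thebibliography}{99}

\bibitem{AC} H.~W. Alt, L.~A. Caffarelli, \emph{Existence and regularity for a minimum problem with free boundary}, J. Reine Angew. Math. 325 (1981), 105--144.

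\bibitem{BNST} B. Brandolini, C. Nitsch, P. Salani, C. Trombetti, \emph{On the stability of the Serrin problem}, J. Differential Equations 245 (2008), 1566--1583.

\bibitem{CGPS} A. Cianchi, J. Gon\c{c}alves da Silva, G. Poggesi, P. Salani, \emph{Stability for overdetermined anisotropic $p$-Laplacian problems}, arXiv:2612.14529.

\bibitem{CMV} G. Ciraolo, R. Magnanini, V. Vespri, \emph{Symmetry and linear stability in Serrin's overdetermined problem via the stability of the parallel surface problem}, arXiv:1501.07531.

\bibitem{Fe} W.~M. Feldman, \emph{Stability of Serrin's problem and dynamic stability of a model for contact angle motion}, SIAM J. Math. Anal. 50 (2018), 3303--3326.

\bibitem{GO} A. Gilsbach, M. Onodera, \emph{Linear stability estimates for Serrin's problem via a modified implicit function theorem}, Calc. Var. Partial Differential Equations 60 (2021); arXiv:2103.07072.

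\bibitem{Gr} P. Grisvard, \emph{Elliptic Problems in Nonsmooth Domains}, Pitman, Boston, 1985.

\bibitem{HHP} L. Hauswirth, F. H\'elein, F. Pacard, \emph{On an overdetermined elliptic problem}, Pacific J. Math. 250 (2011), 319--334.

\bibitem{HJZ} X. Hu, F. Jiang, Q. Zhao, \emph{Sharp stability of the Serrin problem for the $(n-1)$-Monge--Amp\`ere equation}, arXiv:2612.32698.

\bibitem{LP} P.-L. Lions, F. Pacella, \emph{Isoperimetric inequalities for convex cones}, Proc. Amer. Math. Soc. 109 (1990), 477--485.

\bibitem{MP2} R. Magnanini, G. Poggesi, \emph{Serrin's problem and Alexandrov's Soap Bubble Theorem: enhanced stability via integral identities}, Indiana Univ. Math. J. 69 (2020), 1181--1205.

\bibitem{MP3} R. Magnanini, G. Poggesi, \emph{Nearly optimal stability for Serrin's problem and the Soap Bubble theorem}, Calc. Var. Partial Differential Equations 59 (2020), Paper 35.

\bibitem{MP6} R. Magnanini, G. Poggesi, \emph{Interpolating estimates with applications to some quantitative symmetry results}, Math. Eng. 5 (2023).

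\bibitem{Ma} V. Maz'ya, \emph{On the boundedness of first derivatives for solutions to the Neumann--Laplace problem in a convex domain}, J. Math. Sci. (N.Y.) 159 (2009), 104--112.

\bibitem{PPR} F. Pacella, G. Poggesi, A. Roncoroni, \emph{Optimal quantitative stability for a Serrin-type problem in convex cones}, arXiv:2309.02128.

\bibitem{PT} F. Pacella, G. Tralli, \emph{Overdetermined problems and constant mean curvature surfaces in cones}, Rev. Mat. Iberoam. 36 (2020), 841--867.

\bibitem{Po} G. Poggesi, \emph{Soap bubbles and convex cones: optimal quantitative rigidity}, arXiv:2211.09429.

\bibitem{Se} J. Serrin, \emph{A symmetry problem in potential theory}, Arch. Rational Mech. Anal. 43 (1971), 304--318.

\bibitem{SW} E.~M. Stein, G. Weiss, \emph{On the theory of harmonic functions of several variables. I}, Acta Math. 103 (1960), 25--62.

\bibitem{Ta} G. Talenti, \emph{Elliptic equations and rearrangements}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4) 3 (1976), 697--718.

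\bibitem{We} H.~F. Weinberger, \emph{Remark on the preceding paper of Serrin}, Arch. Rational Mech. Anal. 43 (1971), 319--320.

\end{thebibliography}

\end{document}
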